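\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\title{The moduli stack of log canonical models of foliated surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand\cC{{\mathcal C}}
\newcommand\cM{{\mathcal M}}
\newcommand\cO{{\mathcal O}}
\newcommand\cX{{\mathcal X}}
\newcommand\bC{{\mathbb C}}
\newcommand\bH{{\mathbb H}}
\newcommand\bP{{\mathbb P}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\sF{{\mathscr F}}
\newcommand\sG{{\mathscr G}}
\newcommand\fa{{\mathfrak a}}
\newcommand\fm{{\mathfrak m}}
\newcommand\fp{{\mathfrak p}}
\newcommand\ve{\varepsilon}
\newcommand\wh{\widehat}
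\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\begin{abstract}
The log canonical model of a foliated surface of general type is an algebraic space on which $K_\sF$ is not $\bQ$-Cartier at the cusps, and for this reason its moduli functor has been expected not to be algebraic. We prove that it is algebraic: log canonical models with fixed Hilbert function form a separated Deligne--Mumford stack of finite type. The main point is that a cusp has no non-trivial deformation to which its foliation extends.

We also prove the invariance of all large plurigenera, and we show that this stack cannot be compactified by surfaces polarized by $K_\sF$.
\end{abstract}

\maketitle

\section*{Introduction}
A foliated surface of general type has a unique canonical model $(X,\sF)$, on which $K_\sF$ is positive on every curve (see \cite{McQ08} and \cite{Bru15}). To classify such foliations, one would like a moduli space of these models. There are two known obstacles.

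The first is that canonical singularities are not an open condition, as the vector fields $x\partial_x+\lambda y\partial_y$ show \cite{Bru01}. Chen \cite{Che21b} deals with this by admitting log canonical singularities.

The second comes from the \emph{cusps}, which arise by contracting cycles of invariant rational curves. The contraction is made in the category of algebraic spaces, and McQuillan showed that $K_\sF$ is never $\bQ$-Cartier at a cusp. So $K_\sF$ is not a polarization and the canonical ring is not finitely generated. It has therefore been expected that the moduli functor of these models is not algebraic (see the introduction of \cite{Che21b}).

Hacon and Langer \cite{HL21} proved birational boundedness, and later work has replaced $X$ by a partial resolution polarized by $K_\sF+\ve K_X$. Chen \cite{Che21a,Che21b} proved boundedness and valuative criteria for such resolutions. Spicer, Svaldi and Velazquez \cite{SSV25} constructed a Deligne--Mumford stack of stable foliated surfaces with this polarization, and they leave a moduli theory of McQuillan's models themselves as an open problem.

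In this paper we solve that problem, and the answer is the opposite of the expected one. Let $\cM_P$ be the stack of flat families of log canonical models which satisfy Koll\'ar's condition and have Hilbert function $\chi(mK_\sF)=P(m)$ (see Definitions~\ref{model} and \ref{family}). The cusps are contracted, $X$ is not assumed to be projective or $\bQ$-Gorenstein, and the base may be non-reduced. (See Theorems~\ref{algebraic} and \ref{separated}.)

\begin{thm}\label{A}
For every function $P:\bZ_{\geq0}\to\bZ$, the stack $\cM_P$ is a separated Deligne--Mumford stack of finite type over $\bC$. In particular, it has a coarse moduli space, which is a separated algebraic space of finite type.
\end{thm}

The new ingredient is local. The cusps of Hilbert modular varieties of dimension at least three are rigid \cite{FK74}, but surface cusps are not, and many of them are smoothable \cite{Loo81}. We show that the foliation restores rigidity. (See Theorems~\ref{rigid} and \ref{trivial}.)

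\begin{thm}\label{B}
Let $x$ be a cusp of a foliated surface $(X,\sF)$. Consider a flat deformation of the germ $(X,x)$ such that $\sF$ extends to its smooth locus. Then, after completion at $x$, the deformation of the surface and of the foliation is trivial.
\end{thm}

No condition on $K_\sF$ or $K_X$ is imposed here. As in Schlessinger's work on quotient singularities \cite{Sch71}, we study the punctured neighborhood $U$ of $x$. The eigenvalues along the exceptional cycle are irrational, which makes differentiation along the leaves essentially invertible. We use this twice. It shows that a deformation of $(U,\sF)$ can only reglue $U$ along the leaves. Then, by local duality, it shows that no such regluing extends over $x$.

Theorem~\ref{B} gives a simultaneous resolution of the cusps over any base, and this resolution is canonically polarized. From there we follow the standard approach to moduli, using \cite{Kol85} and \cite{Kol08}.

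As an application, we remove the divisibility condition from the invariance of plurigenera in \cite{Che21b}. For smooth families with reduced singularities, see \cite{CF18}. (See Section~\ref{sec:pluri}.)

\begin{thm}\label{C}
There is an integer $m_P$ such that $H^i(X,mK_\sF)=0$ for all $i>0$, all $m\geq m_P$, and all $(X,\sF)$ in $\cM_P$. So $h^0(X,mK_\sF)=P(m)$ for $m\geq m_P$. Moreover, the number and the types of the cusps are locally constant on $\cM_P$, and finite generation of the canonical ring is a deformation invariant.
\end{thm}

One may then hope to dispense with the perturbation $\ve K_X$ at the boundary too. We show that this is impossible, even when there are no cusps. (See Section~\ref{sec:limit}.)

\begin{thm}\label{D}
There are a smooth pointed curve $(T,0)$ and a family of log canonical models over $T\setminus\{0\}$, with $K_\sF$ Cartier and ample, with the following property. For no finite cover $T'\to T$ does the family extend to a normal threefold, proper over $T'$, on which the foliation is log canonical and $K_\sF$ is $\bQ$-Cartier and ample over $T'$.
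\end{thm}

The construction rests on an example of Keel \cite{Kee99}. Foliations of rank one with nef and big canonical divisor and no canonical model also appear in \cite{CMS26}. We do not address the quasi-projectivity of the coarse moduli space.

\section{Preliminaries}
We work over $\bC$, and base schemes are of finite type. A \emph{surface} is an irreducible normal separated algebraic space of finite type and dimension two. We use Mumford's pullback and intersection pairing. Derivations of complete local rings are understood to be continuous.

\subsection{Log canonical singularities}
A foliation $\sF$ of rank one on a normal space $X$ is a saturated subsheaf $T_\sF\subset T_X$ of rank one. Its dual is $\cO_X(K_\sF)$, and $d_\sF:\cO_X\to\cO_X(K_\sF)$ is differentiation along the leaves. Suppose $K_\sF$ is $\bQ$-Cartier. Then $\sF$ is \emph{canonical} if all discrepancies are $\geq0$. It is \emph{log canonical} if invariant divisors have discrepancy $\geq0$ and the other divisors have discrepancy $\geq-1$.

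We call a vector field $\partial$ \emph{nilpotent} at a closed point $x$ if $\partial\fm_x\subset\fm_x$ and $\partial$ acts nilpotently on $\fm_x/\fm_x^2$. On the local index one cover of $K_\sF$, the foliation is generated by a vector field. By \cite[Fact I.ii.4]{MP13}, $\sF$ is log canonical if and only if this vector field is nowhere nilpotent.

We will use a standard consequence of Chevalley's lemma and Zariski's subspace theorem. Let $x$ be a closed point of a normal variety, lying on the center of a divisor $F$. Then
\begin{equation}\label{chev}
\{g\in\cO_x : \ord_Fg\geq k\}\subset\fm_x^2\qquad\text{for }k\gg0.
\end{equation}
The following three lemmas are essentially known (compare \cite{McQ08}, \cite{MP13} and \cite{SSV25}). We prove them in the form we need.

\begin{lem}\label{cartier}
Let $x$ be a point of a foliated surface at which $K_\sF$ is $\bQ$-Cartier and $\sF$ is log canonical but not canonical. Then $K_\sF$ is Cartier at $x$.
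\end{lem}
\begin{proof}
Let $(X',x')$ be the index one cover and $\partial$ a generator, which we take to be an eigenvector of the covering group. There is a non-invariant divisor over $x$, hence a non-invariant divisor $F$ over $x'$. Let $z$ be a local equation of $F$. Write $\partial=z^a\partial'$ at the generic point of $F$, where $\partial'$ is regular and $u=(\partial'z)|_F\neq0$.

Let $V_k\subset\bC(F)$ be the $k$-th graded piece of $\cO_{x'}$ for $\ord_F$. Each $V_k$ is finite-dimensional, $V_0=\bC$, and $\dim V_k\geq2$ for some $k$. The map $V_k\to V_{k+a-1}$ induced by $\partial$ is multiplication by $ku$, so it is injective for $k>0$. Iterating it excludes $a\leq0$. If $a\geq2$, then $\partial$ is nilpotent by \eqref{chev}. So $a=1$.

Now $u$ preserves a non-zero finite-dimensional space, so it is constant. By \eqref{chev}, the eigenvalues of $\partial$ on $\fm_{x'}/\fm_{x'}^2$ lie in $u\bZ_{>0}$. The covering group acts on $\partial$ by a faithful character, whose values must preserve this set of eigenvalues. Hence the group is trivial.
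\end{proof}

\begin{lem}\label{closed}
Let $X\to S$ be flat of finite type with normal fibers, and let $\partial$ be a vector field on $X$ over $S$. Then the set of points at which $\partial$ is nilpotent on the fiber is closed.
\end{lem}
\begin{proof}
The set is constructible, since it is defined by an endomorphism of the restriction of $\Omega_{X/S}$ to the zero scheme of $\partial$. After a base change, we may thus assume that $S$ is a smooth curve and that $\partial$ is nilpotent at all points of a section other than $x$.

The ring $R=\wh\cO_{X,x}$ is a normal domain. Let $\fp\subset R$ be the ideal of the section. Then $\partial R\subset\fp$, and $\partial$ is nilpotent on $\fp R_\fp/\fp^2R_\fp$. Hence it is nilpotent on $R/\fp^{(k)}$ for every $k$. By Chevalley's lemma, $\fp^{(k)}\subset\fm_x^2$ for $k\gg0$. So $\partial$ is nilpotent at $x$.
\end{proof}

Consider now a foliation tangent to the fibers of a morphism to a smooth curve $T$. A prime divisor in a fiber is called \emph{vertical}, and it is invariant. A generator of the foliation at the generic point of an invariant divisor lifts to a generator on any finite cover. Therefore, under a finite cover, \emph{the discrepancy of a vertical divisor is multiplied by the ramification index}.

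\begin{lem}\label{vertical}
Let $V$ be a normal variety over $T$, let $M$ be a $\bQ$-Cartier Weil divisor, and let $d:\cO_V\to\cO_V(M)$ be a derivation over $T$. Suppose that the vector fields induced on the local index one covers of $M$ are nowhere nilpotent. Let $p:W\to V$ be birational with $W$ normal, and let $\sF_W$ be the induced foliation. Then every vertical divisor has coefficient $\geq0$ in $K_{\sF_W}-p^*M$.
\end{lem}
\begin{proof}
By the remark above, we may assume that $d$ is a vector field $\partial$. Suppose the coefficient of $F=(z=0)$ is negative. Then $\partial=z\partial'$, where $\partial'$ is regular at the generic point of $F$ and tangent to $F$. So $\ord_F\partial^kg\geq k$ for every regular function $g$. By \eqref{chev}, $\partial$ is nilpotent on the center of $F$, which is a contradiction.
\end{proof}

\subsection{Cusps and log canonical models}
\begin{defn}
A \emph{cusp cycle} on a smooth foliated surface $(Y,\sG)$ is a negative definite simple normal crossing cycle $Z=\sum C_i$ of invariant rational curves, such that the singular points of $\sG$ on $Z$ are the nodes of $Z$ and each has two non-zero eigenvalues. A point $x$ of $(X,\sF)$ is a \emph{cusp} if the exceptional curve of the minimal log resolution $\pi:(Y,\sG)\to(X,\sF)$ of $x$ is a cusp cycle.
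\end{defn}

These are the contractions of McQuillan's elliptic Gorenstein leaves. We recall their properties.
\begin{enumerate}
\item[(C1)] $X$ is Gorenstein at $x$ and $K_Y+Z=\pi^*K_X$. The germ $(X,x)$ is determined by the cycle of numbers $C_i^2$ (\cite{Lau73}, \cite{Lau77}).
\item[(C2)] $\cO_{C_i}(K_\sG)$ is the sheaf of forms on $C_i$ with logarithmic poles at the two nodes, so $K_\sG\cdot C_i=0$. The line bundle $\cO_Z(K_\sG)$ is not torsion \cite[Fact III.0.4 and Theorem IV.2.2]{McQ08}.
\item[(C3)] The ratio of the eigenvalues at each node is irrational.
\item[(C4)] $\pi_*\cO_Y(mK_\sG)=\cO_X(mK_\sF)$ for all $m$. For $m\neq0$, the sheaf $\cO_Z(mK_\sG)$ has no cohomology and $R^1\pi_*\cO_Y(mK_\sG)=0$.
\end{enumerate}
For (C3), let $-\lambda_i$ be the Camacho--Sad index of $C_i$ at its node with $C_{i+1}$. The Camacho--Sad formula gives $\lambda_i=-C_i^2-1/\lambda_{i-1}$. So $\lambda_i$ is a fixed point of the monodromy of the cusp, which is a hyperbolic element of $\mathrm{SL}_2(\bZ)$. Property (C4) follows from (C2), the negativity of $Z$, and the vanishing of $R^1\pi_*\cO_Y(K_Y+mK_\sG)$.

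Let $E_x$ be the divisor supported on $Z$ with $E_x\cdot C_i=-e$ for all $i$. Here $e$ is the least positive integer such that $E_x$ is integral and $\pi$ is the blowup of
\[\fa=\pi_*\cO_Y(-E_x),\]
with $\fa\,\cO_Y=\cO_Y(-E_x)$. The ideal $\fa$ is canonically attached to the ring $\wh\cO_{X,x}$. By (C1), the coefficients of $E_x$ depend only on the weighted dual graph.

\begin{defn}\label{model}
A \emph{log canonical model} is a proper foliated surface $(X,\sF)$ such that
\begin{enumerate}
\item away from the cusps, $K_\sF$ is $\bQ$-Cartier and $\sF$ is log canonical, and
\item $K_\sF^2>0$ and $K_\sF\cdot C>0$ for every curve $C$.
\end{enumerate}
Its \emph{resolved model} is $(Y,\sG,E)$, where $Y\to X$ is the minimal log resolution of all the cusps and $E=\sum_xE_x$.
\end{defn}

This includes the canonical models of general type of \cite{McQ08} and the log canonical models of general type of \cite{Che21b}. We do not require the non-canonical points to be cyclic quotient singularities (but see Remark~\ref{mild}).

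\subsection{Families}
\begin{defn}\label{family}
A \emph{family of foliated surfaces} over $S$ consists of
\begin{enumerate}
\item a flat separated morphism $f:X\to S$ of algebraic spaces of finite type whose fibers are surfaces,
\item a line bundle $L$ on the smooth locus $j:X^\circ\to X$ of $f$, and
\item an $\cO_S$-derivation $d:\cO_{X^\circ}\to L$ such that $\Omega_{X^\circ/S}\to L$ is surjective away from finitely many points of each fiber.
\end{enumerate}
Each fiber then carries a foliation $\sF_s$. The family satisfies \emph{Koll\'ar's condition} if, for every $m\in\bZ$, the sheaf $L^{[m]}=j_*L^{\otimes m}$ is flat over $S$ and restricts to $\cO_{X_s}(mK_{\sF_s})$ on each fiber.

We let $\cM_P(S)$ be the groupoid of proper families which satisfy Koll\'ar's condition and whose fibers are log canonical models with Hilbert function $P$.
\end{defn}

Koll\'ar's condition is preserved by base change \cite{Kol08}. Suppose it holds and $rK_{\sF_s}$ is Cartier at $x$. Then $L^{[r]}$ is invertible near $x$, and the associated cyclic cover is flat over $S$ with normal fibers. So, by Lemma~\ref{closed}, log canonicity of the fibers is an open condition near $x$.

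\section{Rigidity of cusps}
Fix a cusp $x$ and put $R=\wh\cO_{X,x}$. In the next two subsections, $Y$ denotes the base change of the resolution to $\Spec R$, and $U=Y\setminus Z$ is the punctured spectrum of $R$. We write $K=\cO_Y(K_\sG)$.

\subsection{Partial connections near a cusp cycle}
A \emph{partial connection} on a sheaf $M$ is a $\bC$-linear map $\nabla:M\to M\otimes K$ satisfying the Leibniz rule with respect to $d_\sG$. We denote this two-term complex by $M^\bullet$. We call it \emph{acyclic} if its hypercohomology vanishes, that is, if $\nabla$ is bijective on all cohomology groups.

\begin{lem}\label{P1}
Let $M$ be a line bundle on some $C_i$ with a partial connection. If its residue at a node is not an integer, then $M^\bullet$ is acyclic.
\end{lem}
\begin{proof}
By (C2), $\nabla$ is a logarithmic connection on $\bP^1$ with poles at $0$ and $\infty$. In a standard trivialization it is $z\partial_z+c$, where $c\notin\bZ$ is a constant. It multiplies $z^k$ by $k+c\neq0$, so it is bijective on the standard \v Cech complex.
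\end{proof}

\begin{lem}\label{restrict}
Let $M$ be a line bundle on $Y$ with a partial connection such that $\nabla M\subset\fm_pM\otimes K$ at each node $p$. Then $M(-Z)^\bullet$ is acyclic, and the restriction maps give
\[\bH^i(U,M^\bullet)\cong\bH^i(Y,M^\bullet)\cong\bH^i(Z,M^\bullet|_Z).\]
\end{lem}
\begin{proof}
The curves $C_i$ are invariant, so $M(D)$ has an induced partial connection for every $D=\sum d_iC_i$. Near a node, write $C_i=(v=0)$ and $C_j=(u=0)$, and take a generator of $T_\sG$ with linear part $u\partial_u+\lambda v\partial_v$. The residue of $M(D)/M(D-C_i)$ at this node is $-d_j-\lambda d_i$. By (C3) and Lemma~\ref{P1}, this quotient is acyclic whenever $d_i\neq0$.

For each $n\geq1$, both $M(-Z)/M(-nZ)$ and $M(nZ)/M$ are successive extensions of such quotients, so they are acyclic. From the first and the theorem on formal functions, $M(-Z)^\bullet$ is acyclic. This gives the second isomorphism. The first one follows by taking the direct limit of the $M(nZ)$.
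\end{proof}

A generator of $T_\sG$ is part of a basis of $T_Y(-\log Z)$ at each point of $Z$. So
\[N=T_Y(-\log Z)/T_\sG\]
is a line bundle, and $N\cong K$ by (C1). It carries the Bott connection $\nabla_\partial w=[\partial,w]$.

\begin{prop}\label{key}
The following hold.
\begin{enumerate}
\item The map $d_\sF:R\to H^0(U,K)$ is surjective.
\item The complex $N^\bullet$ is acyclic both on $Y$ and on $U$.
\item Let $A$ be a local Artin $\bC$-algebra. Then every $A$-automorphism of $R\otimes A$ preserves $\fa\otimes A$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By (C4), we have $H^0(U,K)=H^0(Y,K)=H^0(Y,K(-Z))$. By Lemma~\ref{restrict} for $M=\cO_Y$, this is the image of $H^0(Y,\cO_Y(-Z))$.

(2) At a node $p$, the bracket of two logarithmic vector fields lies in $\fm_pT_Y(-\log Z)$. So Lemma~\ref{restrict} applies to $N$. The terms of $N^\bullet|_Z$ are $K|_Z$ and $K^2|_Z$, which have no cohomology by (C4).

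(3) Let $w$ be a derivation of $R$. Its image in $H^0(U,N)$ extends to $Y$ by (C4). It then lifts to a section $w'$ of $T_Y(-\log Z)$, as $H^1(Y,T_\sG)=0$. The difference $w-w'\in H^0(U,T_\sG)$ also extends to $Y$. So $w$ is regular on $Y$ and tangent to each $C_i$, and hence $w(\fa)\subset\fa$. Now an $A$-automorphism of $R\otimes A$ is the composite of an automorphism of $R$ and the exponential of an element of $\mathrm{Der}(R)\otimes\fm_A$. Both preserve $\fa\otimes A$.
\end{proof}

\subsection{Infinitesimal deformations}
\begin{thm}\label{rigid}
Let $A$ be a local Artin $\bC$-algebra.
\begin{enumerate}
\item Let $R_A$ be a flat $A$-algebra with $R_A/\fm_AR_A=R$, and let $U_A$ be its punctured spectrum. Let $L$ be a line bundle on $U_A$ and $d:\cO_{U_A}\to L$ an $A$-derivation lifting $d_\sF$. Then $(R_A,L,d)$ is the trivial deformation.
\item Let $\wh Y$ be the formal completion of $Y$ along $Z$. Then every deformation of $(\wh Y,K,d_\sG)$ over $A$ is trivial.
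\end{enumerate}
In both cases, any trivialization over a quotient of $A$ extends to $A$.
\end{thm}
\begin{proof}
By induction, we may assume that a trivialization is given over $A/(\ve)$, where $\ve\fm_A=0$. We divide the proof into several steps.

\textit{Step 1.} Consider case (1). Since $U$ is regular, the trivialization of the underlying scheme extends over the members $U_\alpha$ of an affine cover. These local trivializations differ by automorphisms $1+\ve\xi_{\alpha\beta}$, where the $\xi_{\alpha\beta}$ are vector fields. In the chart $U_\alpha$, the foliation is the graph of $\ve\varphi_\alpha$ for some $\varphi_\alpha\in\mathrm{Hom}(T_\sF,N)$. The pair $(\xi,\varphi)$ is a $1$-cocycle of the complex
\[T_U\longrightarrow N\otimes K,\qquad w\longmapsto\big(\partial\mapsto[\partial,w]\big),\]
and changing the local trivializations changes it by an arbitrary coboundary. This complex is an extension of $N^\bullet$ by the sheaf $T_\sF$ in degree zero. By Proposition~\ref{key}(2), we may assume that $\varphi=0$ and that $\xi$ is a cocycle with values in $T_\sF$.

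\textit{Step 2.} We claim that $\xi=0$ in $H^1(U,T_\sF)$. Let $g\in R$. The element $g\otimes1$ of $R_A/\ve R_A$ lifts to $R_A$. In the chart $U_\alpha$, a lift has the form $g\otimes1+\ve g_\alpha$. Comparing the charts, we see that $\xi_{\alpha\beta}(g)$ is a coboundary. That is,
\[\xi\cdot d_\sF g=0\quad\text{in }H^1(U,\cO_U).\]
By Proposition~\ref{key}(1), we get $\xi\cdot s=0$ for every $s\in H^0(U,K)$.

Put $Q=H^0(U,T_\sF)$. Then $H^1(U,T_\sF)=H^2_\fm(Q)$ and $H^0(U,K)=\mathrm{Hom}_R(Q,R)$. As $R$ is Gorenstein, local duality says that the pairing
\[H^2_\fm(Q)\times\mathrm{Hom}_R(Q,R)\longrightarrow H^2_\fm(R)=H^1(U,\cO_U)\]
is non-degenerate. This proves the claim.

So the trivialization extends to $(U_A,L,d)$. Since $R_A$ is flat over $A$ and $R$ has depth two, we have $R_A=H^0(U_A,\cO_{U_A})$. This proves (1).

\textit{Step 3.} In case (2), the construction of Step 1 gives a class in $\bH^1$ of the complex $T_Y\to(T_Y/T_\sG)\otimes K$. By the theorem on formal functions, we may compute this group on $Y$. The filtration $T_\sG\subset T_Y(-\log Z)\subset T_Y$ induces a filtration of the complex, with quotients
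\[T_\sG,\qquad N^\bullet,\qquad\bigoplus_i\cO_{C_i}(C_i)^\bullet.\]
The first has $H^1=0$ by (C4). The second is acyclic by Proposition~\ref{key}(2). The third is acyclic by Lemma~\ref{P1}, since its residues are $-\lambda$ in the notation of Lemma~\ref{restrict}. So the class vanishes.
\end{proof}

\subsection{Cusps in families}
\begin{thm}\label{trivial}
Let $(X,L,d)\to S$ be a family of foliated surfaces, and let $x$ be a cusp of the fiber $X_s$. Put $A=\wh\cO_{S,s}$ and $R=\wh\cO_{X_s,x}$.
\begin{enumerate}
\item There is an $A$-isomorphism $\wh\cO_{X,x}\cong R\,\wh\otimes\,A$ which identifies $(L,d)$ with the constant foliation. In particular, Koll\'ar's condition holds at $x$.
\item $(X,x)$ and $(X_s\times S,(x,s))$ have a common \'etale neighborhood $V$ over $S$. The ideal $\fa\otimes\cO_S$ on $V$ does not depend on the choice of the product structure.
\item After shrinking $V$, the blowup $V'$ of this ideal is smooth over $S$, and $(L,d)$ extends canonically to $V'$. In every fiber, each connected component of the exceptional curve is a cusp cycle with the same weighted dual graph as at $x$.
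\end{enumerate}
\end{thm}
\begin{proof}
(1) Apply Theorem~\ref{rigid}(1) to the rings $A/\fm_A^n$ and pass to the limit. We obtain $\wh\cO_{X,x}\cong R\,\wh\otimes\,A$, and the two foliations agree modulo every $\fm_A^n$.

Let $T_0$ and $N_0$ be the tangent and normal bundles of the constant foliation on the smooth locus of $\Spec\wh\cO_{X,x}$. By Krull's theorem, the map $L^{-1}\to N_0$ is zero in the local ring at the generic point of the closed fiber. By flatness, elements outside $\fm_A\wh\cO_{X,x}$ are not zero divisors. So this map is zero everywhere. The resulting map $L^{-1}\to T_0$ is an isomorphism along the punctured closed fiber. It is then an isomorphism everywhere, because the closure of a non-empty divisor would meet the closed fiber in dimension at least one. Koll\'ar's condition follows, since $j_*$ commutes with flat base change.

(2) The first statement follows from (1) and Artin approximation \cite[Corollary 2.6]{Art69}. The second can be checked in the completed local rings modulo powers of the maximal ideal of the base. There it is Proposition~\ref{key}(3).

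(3) $V'$ is the pullback of the resolution of $X_s$, so it is smooth over $S$. Let $T\subset T_{V'/S}$ be the subsheaf of vector fields which are tangent to the foliation away from the exceptional divisor. Its formation commutes with flat base change. By (1) and (2), it becomes the constant sheaf $T_\sG$ over $\wh\cO_{X,x}$. So, after shrinking $V$, it is invertible and tangent to the exceptional divisor, and its dual extends $L$. Having non-zero eigenvalues at the nodes and no other singular point on the cycle is an open condition.
\end{proof}

\begin{lem}\label{spread}
Let $Y\to S$ be a proper family of foliated surfaces, and let $Z=\sum C_i$ be a cusp cycle in the smooth locus of $Y_s$. Over an \'etale neighborhood of $s$, the $C_i$ extend to smooth relative curves $\cC_i$ which form a cusp cycle in every fiber. A relative effective Cartier divisor whose fiber over $s$ is $\sum e_iC_i$ coincides with $\sum e_i\cC_i$ near $s$.
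\end{lem}
\begin{proof}
By Theorem~\ref{rigid}(2), each $C_i$ lifts to an invariant curve over every infinitesimal neighborhood of $s$. Since $C_i^2<0$, the relative Hilbert space is \'etale over $S$ at $[C_i]$. This gives $\cC_i$. It is invariant to all orders along $C_i$, hence over a neighborhood of $s$. The other conditions on a cusp cycle are open.

For $D=\sum e_iC_i$, the group $H^0(\cO_D(D))$ is dual to $H^1(\cO_D(K_{Y_s}))$, which is zero by Grauert--Riemenschneider vanishing. So the Hilbert space is unramified at $[D]$, which proves the last statement.
\end{proof}

\section{Boundedness of resolved models}
For the models considered in \cite{Che21b}, the following is a variant of the boundedness theorem proved there. We give a direct proof, since our surfaces need not be log canonical.

\begin{prop}\label{bounded}
Fix $P$. There is a positive integer $n_P$ such that
\[H=n_PK_\sG-E\]
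is Cartier and ample for the resolved model $(Y,\sG,E)$ of every log canonical model with Hilbert function $P$. The polarized surfaces $(Y,H)$, the divisors $E$, and the sheaves $\cO_Y(K_\sG)$ form a bounded family.
\end{prop}
\begin{proof}
Below, ``bounded'' means bounded in terms of $P$.

\textit{Step 1.} The function $P$ determines $K_\sF^2$, $K_\sF\cdot K_X$ and $\chi(\cO_X)$, and there is a bounded $r$ such that $rK_\sF$ is Cartier away from the cusps. This is \cite[Proposition 4.1]{HL21} for canonical models. As observed in \cite[Section 3]{Che21b}, points where $K_\sF$ is Cartier contribute nothing to the Riemann--Roch formula used in its proof. So it holds in our setting by Lemma~\ref{cartier}.

\textit{Step 2.} Let $\rho:W\to X$ be the minimal resolution of all singularities, and put $B=r\rho^*K_\sF$. This is a nef and big Cartier divisor, with degree zero exactly on the $\rho$-exceptional curves. The numbers $B^2$ and $B\cdot K_W$ are bounded. Every $K_W$-negative extremal ray is spanned by a non-exceptional curve $C$ with $-K_W\cdot C\leq3$. So $M=K_W+3B$ is nef. Together with the Hodge index theorem, this bounds $K_W^2$.

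For $k\geq1$, the function $h^0(K_W+kB)$ is a quadratic polynomial in $k$. So there is a nef and big divisor $\Gamma\in|K_W+kB|$ for some $k\in\{4,5,6\}$. Since $H^1(\cO_W(-\Gamma))=0$, the irregularity $q(W)\leq p_a(\Gamma)$ is bounded. As $1-q(W)\leq\chi(\cO_W)\leq\chi(\cO_X)$, Noether's formula bounds $b_2(W)$.

\textit{Step 3.} By Riemann--Roch, there is $D\in|kB|$ for some bounded $k>0$. Let $Z_W$ be the reduced preimage of the cusps. By (C4), we have $D\geq Z_W$. Every component $C$ of $D$ satisfies
\[C^2\geq-2-K_W\cdot C\geq-2-M\cdot D.\]
Since $b_2(W)$ is bounded, there are only finitely many possibilities for the weighted dual graph of $Z_W$, and hence for the coefficients of $E$.

Let $C$ be a non-exceptional curve, of multiplicity $\mu\geq0$ in $D$. Then $\mu\leq B\cdot D$ and $Z_W\cdot C\leq D\cdot C-\mu C^2$. As $B\cdot C\geq1$, we get $Z_W\cdot C\leq c\,B\cdot C$ with $c$ bounded. So $E\cdot C\leq c'K_\sG\cdot C$, with $c'$ bounded, for every curve $C\subset Y$ not contained in $E$. The divisor $-E$ is positive on the components of $E$. By the Nakai--Moishezon criterion, $H$ is ample for a suitable $n_P$.

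\textit{Step 4.} There are finitely many possibilities for $H^2$, $H\cdot K_Y$ and $\chi(\cO_Y)$. Normal polarized surfaces with a given Hilbert polynomial are bounded \cite[Theorem 2.1.2]{Kol85}. The divisors $E$ have bounded degree. Finally, $\cO_Y(K_\sG)$ is the double dual of a torsion-free quotient of $\Omega_Y$ of bounded degree, and such quotients are bounded by Grothendieck's lemma \cite[Lemma 1.7.9]{HuL10}.
\end{proof}

\section{Algebraicity of \texorpdfstring{$\cM_P$}{M\_P}}
\subsection{Simultaneous resolution of cusps}
A \emph{resolved family} over $S$ is a proper family of foliated surfaces $(Y,L,d)$ satisfying Koll\'ar's condition, together with a relative effective Cartier divisor $E$, such that each fiber is a resolved model.

\begin{prop}\label{equiv}
The stack $\cM_P$ is isomorphic to the stack of resolved families whose fibers come from log canonical models with Hilbert function $P$.
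\end{prop}
\begin{proof}
\textit{Step 1.} Let $X\to S$ be in $\cM_P(S)$. Near a point which is not a cusp, some $L^{[r]}$ with $r>0$ is invertible. So the cusps of the fibers form a closed subset of $X$. By Theorem~\ref{trivial}, the local ideals $\fa\otimes\cO_S$ descend to an ideal sheaf $\fa_X$ cosupported on this subset.

Let $\pi:Y\to X$ be its blowup, with $\fa_X\cO_Y=\cO_Y(-E)$. By Theorem~\ref{trivial}(3), this is a resolved family. By the product descriptions in that theorem, its formation commutes with base change and $\pi_*\cO_Y=\cO_X$. An isomorphism of two such resolved families preserves the fibers of $\pi$, so it descends uniquely. Hence the functor $X\mapsto Y$ is fully faithful.

\textit{Step 2.} Let $(Y,L,d,E)$ be a resolved family. It is enough to show that it is in the image \'etale locally on $S$. By Lemma~\ref{spread}, we may assume that $E$ is a disjoint union of divisors $E_k$ whose fibers over $S$ are connected.

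The line bundle $\cO_{E_k}(-E_k)$ is ample over $S$, and the functions on $S$ extend to all infinitesimal neighborhoods of $E_k$. So, by \cite[Theorems 3.1 and 6.2]{Art70}, there is a proper morphism $\pi:Y\to X$ of algebraic spaces over $S$ which contracts each $E_k$ onto a copy of $S$ and is an isomorphism elsewhere. Taking the Stein factorization, we may assume that $\pi_*\cO_Y=\cO_X$. The space $X$ is proper over $S$.

Let $x\in X$ be the image of a cusp cycle in $Y_s$. By Theorem~\ref{rigid}(2), the completion of $Y$ along this cycle is the product of the completion of $Y_s$ with $\mathrm{Spf}\,\wh\cO_{S,s}$. The theorem on formal functions then gives
\[\wh\cO_{X,x}\cong R\,\wh\otimes\,\wh\cO_{S,s},\]
where $R$ is the complete local ring of the cusp. Hence $X$ is flat over $S$, and $X_s$ is the log canonical model of $Y_s$. Koll\'ar's condition holds at the cusps by Theorem~\ref{trivial}(1). So $X$ is in $\cM_P(S)$.

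\textit{Step 3.} By Proposition~\ref{key}(3), we may compute $\fa_X$ in the product structure of Step 2. With Lemma~\ref{spread}, this gives $\fa_X\cO_Y=\cO_Y(-E)$. So $Y$ maps to the blowup of $\fa_X$. This map is an isomorphism on fibers, hence an isomorphism by flatness. The same product structure shows that $(L,d)$ is the extension of Theorem~\ref{trivial}(3).
\end{proof}

\subsection{Construction of the stack}
\begin{thm}\label{algebraic}
The stack $\cM_P$ is an algebraic stack of finite type with affine stabilizers.
\end{thm}
\begin{proof}
We work with resolved families, and put $n=n_P$.

\textit{Step 1.} Consider the stack of tuples $(Y,H,L,d,E)$ over $S$, where
\begin{enumerate}
\item $Y\to S$ is flat and proper, its fibers are surfaces, and $H$ is a relatively ample line bundle,
\item $L$ is a flat coherent sheaf whose fibers are reflexive of rank one,
\item $d:\Omega_{Y/S}\to L$ is surjective in codimension one on each fiber, and
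\item $E$ is a relative effective Cartier divisor.
\end{enumerate}
This stack is algebraic and locally of finite type. Indeed, so are the stacks of polarized schemes and of coherent sheaves, the Hom and Hilbert functors are representable \cite[Quot and Hilbert Spaces]{Stacks}, and the conditions on the fibers are open.

We require in addition that $L^{\otimes m}$ has a flat relative hull $L^{[m]}$ for $1\leq m\leq n$. By \cite[Theorem 21]{Kol08}, this condition is represented by a monomorphism of finite type. Finally, we add the datum of an isomorphism $L^{[n]}\cong H(E)$, which is represented by an affine morphism of finite type. Let $\mathcal N$ be the resulting algebraic stack.

Since $L^{[n]}$ is invertible, the objects of $\mathcal N$ satisfy Koll\'ar's condition for all $m$. The line bundle $H$ is determined by the other data up to unique isomorphism. So, by Propositions~\ref{bounded} and \ref{equiv}, $\cM_P$ is the full substack of $\mathcal N$ where the fibers are resolved models with Hilbert function $P$.

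\textit{Step 2.} We claim that this substack is open. Suppose the fiber over $s_0$ belongs to it, and let $s$ be near $s_0$. Then $\sG_s$ is log canonical by Lemma~\ref{closed}. By Lemma~\ref{spread}, $E_s$ is supported on cusp cycles, with the same weighted dual graph and the same coefficients as $E_{s_0}$. Since $nK_{\sG_s}=H_s+E_s$, the divisor $K_{\sG_s}$ has positive square and positive degree on every curve not contained in $E_s$. Contracting the cycles therefore gives a log canonical model $X_s$, whose resolved model is the fiber over $s$.

By (C4), we have $\chi(X_s,mK_{\sF_s})=\chi(Y_s,mK_{\sG_s})$ for $m>0$. Also, $\chi(\cO_{X_s})-\chi(\cO_{Y_s})$ is the number of cusps. So the Hilbert function is locally constant. This proves the claim.

\textit{Step 3.} By Proposition~\ref{bounded}, the open substack $\cM_P$ is quasi-compact. Its stabilizers are subgroups of the affine groups $\mathrm{Aut}(Y,H)$.
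\end{proof}

\begin{rmk}\label{mild}
The models of \cite{Che21b} are those whose non-canonical points are smooth points or cyclic quotient singularities. They form an open substack of $\cM_P$. Indeed, their local index one covers are smooth or cyclic quotient singularities \cite[Fact I.2.4]{McQ08}, this class is stable under small deformations \cite[Section 7]{KSB88}, and non-canonical points have index one by Lemma~\ref{cartier}. So Theorem~\ref{A} holds for these models as well.
\end{rmk}

\section{Valuative criterion of separatedness for \texorpdfstring{$\cM_P$}{M\_P}}
We use the following form of the negativity lemma.

\begin{lem}\label{neg}
For $i=1,2$, let $g_i:W\to V_i$ be proper, surjective and generically finite morphisms of normal varieties over a curve $T$. Let $M_i$ be a $\bQ$-Cartier divisor on $V_i$ which is nef over $T$. Suppose that $g_1^*M_1+F_1=g_2^*M_2+F_2$, where $F_i$ is effective and contracted by $g_i$. Then $g_1^*M_1=g_2^*M_2$.
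\end{lem}
\begin{proof}
The divisor $F_1-F_2$ is $g_1$-nef, and its positive part is contracted by $g_1$. Applying \cite[Lemma 3.39]{KM98} to the Stein factorization of $g_1$ gives $F_1\leq F_2$. The other inequality is symmetric.
\end{proof}

\begin{thm}\label{separated}
Let $(T,0)$ be a smooth pointed curve and $X_1,X_2\in\cM_P(T)$. Then every isomorphism between them over $T\setminus\{0\}$ extends uniquely over $T$.
\end{thm}
\begin{proof}
Let $(Y_i,\sG_i)$ be the resolved families. The total spaces $X_i$ and $Y_i$ are normal, and $K_{\sG_i}$ is $\bQ$-Cartier and nef over $T$. Let $W$ be the normalized graph of the birational map $Y_1\dashrightarrow Y_2$, with projections $p_i$. Write
\[K_{\sF_W}=p_i^*K_{\sG_i}+F_i.\]
The divisor $F_i$ is vertical and $p_i$-exceptional. A vector field which is not nilpotent on a fiber is not nilpotent on the total space. So $F_i\geq0$ by Lemma~\ref{vertical}, and Lemma~\ref{neg} gives $p_1^*K_{\sG_1}=p_2^*K_{\sG_2}$.

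A curve in a fiber of $W\to T$ is contracted by $W\to X_i$ if and only if $p_i^*K_{\sG_i}$ has degree zero on it. Hence the proper birational morphisms $W\to X_1$ and $W\to X_2$ have the same fibers, and $X_1\cong X_2$ by Zariski's main theorem. The two foliations are saturated and agree generically, so they agree. Uniqueness is clear.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By Theorems~\ref{algebraic} and \ref{separated}, $\cM_P$ is a separated algebraic stack of finite type. Its stabilizers are proper and affine, hence finite. As the characteristic is zero, it is a Deligne--Mumford stack. The coarse moduli space exists by \cite{KeM97}.
\end{proof}

\section{Invariance of plurigenera}\label{sec:pluri}
\begin{proof}[Proof of Theorem~\ref{C}]
Choose an affine scheme $S$ of finite type which surjects onto $\cM_P$. Let $(Y,L,d,E)$ be the corresponding resolved family. Put $n=n_P$ and $H=L^{[n]}(-E)$. The line bundle $L^{[n]}$ is nef over $S$. By relative Fujita vanishing \cite[Theorem 1.5]{Klr03}, there is a $k>0$ such that
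\[L^{[a]}\otimes H^k\otimes(L^{[n]})^b\]
has no higher cohomology for all $0\leq a<n$ and $b\geq0$. These sheaves are flat over $S$, so the same holds on the fibers. Thus $H^i(Y_s,mK_{\sG_s}-kE_s)=0$ for $i>0$ and $m\geq m_P:=kn$.

The group $H^1(\cO_{kE_s}(mK_{\sG_s}))$ is a quotient of $R^1\pi_*\cO_{Y_s}(mK_{\sG_s})$, which is zero by (C4). Hence $H^i(Y_s,mK_{\sG_s})=0$ for $i>0$. By (C4) again, $H^i(X_s,mK_{\sF_s})=0$.

The statement on the cusps follows from Step 2 of the proof of Theorem~\ref{algebraic}. If there is no cusp, then $K_\sF$ is ample and the canonical ring is finitely generated. If there is a cusp, then $K_\sG$ is nef and big but not semi-ample, by (C2). So the ring is not finitely generated, by a theorem of Zariski \cite[Theorem 2.3.15]{Laz04}.
\end{proof}

\section{Non-existence of limits polarized by \texorpdfstring{$K_\sF$}{K\_F}}\label{sec:limit}
We use two results from \cite{Kee99}.
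\begin{enumerate}
\item If $\cC\to B$ is a family of stable pointed curves with section $\Theta$, then $\omega_{\cC/B}(\Theta)$ has non-negative degree on every complete curve (Theorem 0.4).
\item Let $C$ be a smooth projective complex curve of genus at least two, and let $\Delta\subset C\times C$ be the diagonal. Then $\mathrm{pr}_2^*\omega_C(\Delta)$ is not semi-ample (Theorem 3.0).
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{D}]
\textit{Step 1.} Let $C$ be the Klein quartic and $G=\mathrm{Aut}(C)$, so that $C/G=\bP^1$. Let $G$ act diagonally on $C\times C$. The generic fiber of $(C\times C)/G\to\bP^1$ is a non-hyperelliptic curve of genus three, and the diagonal gives a rational point on it. So it is a smooth plane quartic over $\bC(\bP^1)$ through $o=(0:0:1)$. Clearing denominators, we obtain a form $\Phi_0$ of some bidegree $(a,4)$ on $\bP^1\times\bP^2$, with $a\geq1$, which vanishes on $D=\bP^1\times\{o\}$.

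\textit{Step 2.} Let $\Phi$ be a general form of bidegree $(a,4)$ vanishing on $D$, and put $Y_\Phi=(\Phi=0)$. This surface is smooth. Among quartics through $o$, those which are singular at $o$ or have worse singularities than one node form a subset of codimension at least two. So $(Y_\Phi,D)\to\bP^1$ is a family of stable pointed curves.

Let $\sG$ be the foliation by its fibers. Then $\cO(K_\sG)=\cO(a,1)$ is ample, $D$ is everywhere transverse to $\sG$, and $D^2=-a$. So $K_\sG+D$ is nef and big, and it has degree zero only on $D$. Contract $D$ to a point, of type $\frac1a(1,1)$. Since this singularity is rational, we get a log canonical model $(X_\Phi,\sF)$ on which $K_\sF$ is Cartier and ample, with pullback $K_\sG+D$.

Now take $\Phi_t=\Phi_0+t\Phi$. For a small enough Zariski neighborhood $T$ of $t=0$, the surfaces $X_{\Phi_t}$ form a family of log canonical models over $T\setminus\{0\}$.

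\textit{Step 3.} Suppose that an extension $(\cX,\sF)\to T'$ as in the statement exists. By stable reduction, there is a smooth surface $B$, projective and generically finite over $\bP^1\times T'$, over which our pointed quartics extend to a stable family $(\cC,\Theta)\to B$. The variety $\cC$ is normal, and $M=K_{\cC/B}+\Theta$ is nef over $T'$ by (1).

Let $W$ be the normalized graph of $\cC\dashrightarrow\cX$, with projections $p:W\to\cC$ and $g:W\to\cX$. Away from $t=0$, this rational map is a morphism and $M$ is the pullback of $K_\sF$. So
\[K_{\sF_W}+p_*^{-1}\Theta=p^*M+F_1=g^*K_\sF+F_2,\]
where $F_1$ and $F_2$ are vertical over $T'$.

The sheaf $\cO_\cC(-M)$ is locally generated by a vector field of the form $\partial_u$, $u\partial_u$ or $u\partial_u-v\partial_v$. So $F_1\geq0$ by Lemma~\ref{vertical}, and $F_1$ is $p$-exceptional. Each coefficient of $F_2$ is a positive multiple of the discrepancy of a vertical divisor over $\cX$. As $\sF$ is log canonical, $F_2$ is effective and contracted by $g$. By Lemma~\ref{neg}, we get $p^*M=g^*K_\sF$. Hence $M$ is semi-ample over $T'$.

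\textit{Step 4.} Choose a smooth projective curve $\Gamma$ with a morphism to $B$ which dominates $\bP^1\times\{0\}$. After replacing $\Gamma$ by a finite cover, the map $\Gamma\to\bP^1$ factors through $C$. By the uniqueness of stable models, the pullback of $(\cC,\Theta)$ to $\Gamma$ is the pullback of $(C\times C,\Delta)\to C$. So $\mathrm{pr}_2^*\omega_C(\Delta)$ becomes semi-ample on the finite cover $\Gamma\times C$. It is then semi-ample, which contradicts (2).
\end{proof}

\end{document}
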